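\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}

\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}
\def\crit{\operatorname{Crit}}
\def\Rat{\operatorname{Rat}}
\def\Poly{\operatorname{Poly}}
\def\Res{\operatorname{Res}}
\def\vol{\operatorname{vol}}
\def\C{{\mathbb C}}
\def\hC{\widehat{\mathbb C}}
\def\B{{\mathbb B}}
\def\cA{{\mathcal A}}
\def\CC{{\mathcal C}}
\def\JJ{{\mathcal J}}
\def\KK{{\mathcal K}}
\def\vep{\varepsilon}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}

\begin{document}

\title{Almost every rational map is slowly recurrent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that Lebesgue almost every rational map of degree $d\geq2$ is slowly recurrent, with no assumption of expansion. The same holds for polynomials and for maps with real coefficients. In particular, almost every topological Collet--Eckmann map is Collet--Eckmann.
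\end{abstract}

\section{Introduction}

Consider the space $\Rat_d$ of rational maps
\[
f:\hC\to\hC
\]
of degree $d\geq2$, and the space $\Poly_d$ of polynomials of degree $d$. Both carry a Lebesgue measure class, and a basic problem is to describe the critical orbits of almost every map. A typical map is expected to be either hyperbolic or non-uniformly expanding. For real quadratic polynomials this is a theorem of M.~Lyubich~\cite{Ly} and of A.~Avila and C.~G.~Moreira~\cite{AM}. In $\Rat_d$ the second alternative has positive measure, by work of M.~Rees~\cite{Re} and M.~Aspenberg~\cite{A1}, but the dichotomy is open. The main obstacle to expansion is that a critical orbit may come very close to a critical point.

We need a few definitions. Write $\JJ(f)$ for the Julia set and $\crit(f)$ for the critical set. The map $f$ is \emph{slowly recurrent} if for every $\alpha>0$ there is $C_\alpha>0$ such that
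\begin{equation}\label{sr}
\dist(f^n(c),\crit(f))\geq C_\alpha e^{-\alpha n}\qquad (n\geq1,\ c\in\crit(f)\cap\JJ(f)).
\end{equation}
It is \emph{Collet--Eckmann} (CE) if it has no parabolic cycle and the lower Lyapunov exponent
\[
\underline\chi(c)=\liminf_{n\to\infty}\frac1n\log|Df^n(f(c))|
\]
is positive for each $c\in\crit(f)\cap\JJ(f)$. It is \emph{topological Collet--Eckmann} (TCE) if there are $r>0$ and $\chi>0$ such that all components of $f^{-n}(B(x,r))$, for $x\in\JJ(f)$ and $n\geq1$, have diameter at most $e^{-\chi n}$. With these conventions hyperbolic maps satisfy all three conditions. CE implies TCE, but the converse fails when there are several critical points; see~\cite{PRS}.

Slow recurrence is the standing hypothesis in the perturbation theory of rational CE-maps~\cite{A2,ABC2}. To our knowledge, it has been shown to be Lebesgue typical only for maps with one critical point, or under an expansion hypothesis. For the real quadratic family this is done in~\cite{AM}. B.~Gao and W.~Shen~\cite{GS} treated real polynomial interval maps satisfying a summability condition. For rational maps, M.~Aspenberg~\cite{A2} states the conjecture that almost every CE-map is slowly recurrent.

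More is known for measures coming from potential theory. See J.~Graczyk and G.~\'Swi\c{a}tek~\cite{GSw} for harmonic measure on the boundary of the Mandelbrot set, and the recent preprints~\cite{Bif1,Bif2} for the bifurcation measure. In the dynamical plane, G.~Levin, F.~Przytycki and W.~Shen~\cite{LPS} proved that a unicritical polynomial with $c\in\JJ(f)$ has $\underline\chi(c)\geq0$, and that almost every point approaches $c$ slowly.

Our main theorem proves the conjecture in~\cite{A2} and removes the Collet--Eckmann hypothesis from it.

\begin{Thm}\label{main}
Let $d\geq2$, and let $\mathcal X$ be $\Rat_d$, $\Poly_d$, or the set of maps with real coefficients in one of these spaces. Then Lebesgue almost every $f\in\mathcal X$ is slowly recurrent.
\end{Thm}

\begin{Cor}\label{cor}
The following hold for Lebesgue almost every $f\in\mathcal X$.
\begin{enumerate}[(i)]
\item $\underline\chi(c)\geq0$ for every $c\in\crit(f)\cap\JJ(f)$.
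\item If $f$ is TCE, then it is CE.
\item If $\mathcal X=\Rat_d$ and $f$ is TCE, then $f$ is hyperbolic or $\JJ(f)=\hC$.
\end{enumerate}
\end{Cor}

\begin{Rem}
Infinitely renormalizable maps, maps with Herman rings and possible non-hyperbolic stable components are not set aside in the proof. In particular, we do not need to know whether they have measure zero.
\end{Rem}

\medskip
\noindent\emph{Ideas of the proof.} One step of the proof resembles the idea of \emph{promotion}, due to M.~Aspenberg, M.~Bylund and W.~Cui~\cite{ABC1}. Near a unicritical CE-map they let the first return be very deep, and arrange that each later return is shallower than the one before. The total loss is then controlled by the first depth, and the large scale is eventually reached.

In~\cite{ABC1} the gain at each return comes from the Collet--Eckmann condition. Our proof rests on two facts. In Section~\ref{S:prom}, Montel's theorem forces the depths of the returns that cause a loss to decrease. It follows that exponentially small discs have exponentially small pull-backs. In Section~\ref{S:trans} we show that an exponentially deep return must move with the parameter. Otherwise there is an almost invariant quadratic differential. Each passage near a critical point concentrates its mass further, unless the large scale is reached, and at the large scale one finds an impossible line field. These two facts make the parameter exclusion in Section~\ref{S:excl} short.

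\section{Preliminaries}

Distances, discs $B(x,r)$ and derivatives refer to the metric $|dz|/(1+|z|^2)$. A \emph{standard chart} at $x$ is a rotation taking $x$ to $0$; it maps $B(x,\pi/4)$ onto the unit disc.

We call $f$ \emph{generic} if its critical points are simple, no fixed point has multiplier $1$, and $f^i(c)\neq f^j(c')$ for all critical points $c,c'$ and all $i,j\geq0$ with $(i,c)\neq(j,c')$. For polynomials, the critical point $\infty$ is ignored here. As is well known, the non-generic maps lie in countably many proper algebraic subsets. They therefore have measure zero in each of our spaces.

Until Section~\ref{S:end} we fix a generic map $f$ for which $\CC=\crit(f)\cap\JJ(f)$ is non-empty, and we write $\JJ=\JJ(f)$. The letter $C$ denotes constants that do not depend on the number of iterates. Let $L\geq2$ bound both $|Df|$ and its Lipschitz constant. On $\JJ$, the functions $|Df|$ and $\dist(\cdot,\CC)$ are comparable.

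\subsection{Small discs and returns}

Part (iv) of the next lemma is due to F.~Przytycki~\cite{Pr}.

\begin{Lem}\label{local}
There is $C_0>0$ such that the following hold for $x\in\JJ$ and all small $r>0$.
\begin{enumerate}[(i)]
\item $f(B(x,r))\subset B\big(f(x),r(|Df(x)|+Lr)\big)$.
\item Put $a=|Df(x)|+r$. There is $r'\in\{r/2,r\}$ such that
\[
\dist(f(w),f(x))\geq e^{-C_0r/a}\,ra\qquad(w\in\partial B(x,r')).
\]
\item $f^k(B(x,r))\not\subset B(x,r)$ for all $k\geq1$.
\item At most $C(1+n/\log(1/r))$ indices $j\in[0,n]$ have $\dist(f^j(x),\CC)\leq r$.
\end{enumerate}
\end{Lem}

\begin{proof}
Part (i) is clear, and (iii) follows from Montel's theorem. If $r/a$ is below a suitable constant, then (ii) holds with $r'=r$ by Taylor's formula. Otherwise $x$ is within $Cr$ of a simple critical point, and
\[
\dist(f(w),f(x))\geq C^{-1}\dist(w,x)\dist(w,x'),
\]
where $x'$ is the second nearby preimage of $f(x)$. One of the two circles is at distance at least $r/4$ from $x'$. This gives (ii) if $C_0$ is large.

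If $y\in\JJ$ and $f^k(y)$ are within $r$ of the same critical point, then $f^k(B(y,3r))\subset B(f^k(y),CL^kr^2)$. By (iii) we have $CL^kr>1$, and (iv) follows.
\end{proof}

\subsection{Quadratic differentials}

All quadratic differentials $q$ will be meromorphic on $\hC$ with at most simple poles. Then $|q|$ is a finite measure, whose mass we denote by $\|q\|$. The push-forward $f_*q$ satisfies $|f_*q|\leq f_*|q|$, and its poles lie among the critical values and the images of the poles of $q$. For a bounded Beltrami differential $\nu$ one has $\int(f_*q)\,\nu=\int q\,f^*\nu$. The residue of $q$ at a point is a cotangent vector, and for a smooth vector field $V$ Stokes' theorem gives
\begin{equation}\label{stokes}
\langle q,V\rangle:=\sum_x(\Res_xq)(V(x))=-\frac1\pi\int q\,\bar\partial V.
\end{equation}

Since no fixed point has multiplier $1$, there is a repelling fixed point $z_0$. Choose $z_1\neq z_0$ with $f(z_1)=z_0$, and $z_2$ with $f(z_2)=z_1$. For polynomials take $z_2=\infty$ instead. The set $\cA=\{z_0,z_1,z_2\}$ is forward invariant and, apart from $\infty$ in the polynomial case, misses the critical orbits.

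For $x\notin\cA$ and a cotangent vector $\alpha$ at $x$, let $q_{x,\alpha}$ be the differential with poles in $\cA\cup\{x\}$ and residue $\alpha$ at $x$. In a coordinate where $\cA=\{0,1,\infty\}$,
\[
q_{x,dz}=\frac{x(x-1)}{z(z-1)(z-x)}\,dz^2 .
\]
Hence the spherical density of $|q_{x,\alpha}|$ is at most $C|\alpha|/\dist(\cdot,\cA\cup\{x\})$. We also use the elementary estimate
\begin{equation}\label{dipole}
\int_{|z|<M}\Big|\frac1{z-x}-\frac1{z-x'}\Big|\leq C\ell\log\frac{10M}{\ell}
\qquad(|x|,|x'|\leq M,\ |x-x'|\leq\ell\leq M).
\end{equation}

\section{Pull-backs of small discs}\label{S:prom}

We show that a disc of subexponential size cannot be contracted to exponential size along an orbit in $\JJ$, however deep the returns are. The radii below model the inner radii of the images, as in Lemma~\ref{local}(ii). The device of shrinking a pull-back when it comes near a critical point is also used in~\cite{LPS}.

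\begin{Prop}\label{promotion}
For every $\gamma>0$ there is $\theta>0$ such that the following holds for all large $n$. Let $y_0\in\JJ$, $y_j=f^j(y_0)$ and $k\leq n$. Let $r_0,\dots,r_k\in(0,1/n]$ satisfy
\begin{equation}\label{radii}
r_{j+1}=e^{-2C_0r_j/a_j}\,r_ja_j,\qquad a_j=|Df(y_j)|+r_j.
\end{equation}
If $r_0\geq e^{-\theta n}$, then $r_k\geq e^{-\gamma n}$.
\end{Prop}

\begin{proof}
Put $\sigma_j=-\log r_j$, and call $s_j=-\log a_j\leq\sigma_j$ the \emph{depth} at time $j$. If the proposition fails, then along a sequence $n\to\infty$ we have such data with $\sigma_0=o(n)$ and $\sigma_k>\gamma n$. We pass to subsequences freely.

\medskip\noindent\emph{Step 1: the starting time.} We may assume the following.
\begin{itemize}
\item[$(*)$] For each $h>0$ there is $h'>0$ such that, for large $n$, if $\sigma_i\geq hn$ then $\sigma_j\geq h'n$ for all $j\geq i$.
\end{itemize}
Indeed, consider all limits of $j_n/n$ along subsequences on which $\sigma_{j_n}=o(n)$. They form a non-empty subset of $[0,1]$, which is closed by a diagonal argument. Take a subsequence realising its maximum, and start the orbit at time $j_n$. Since $\sigma_{j+1}\geq\sigma_j-C$, a fall from $hn$ to $o(n)$ takes time at least $hn/(2C)$. So a failure of $(*)$ would give a larger limit.

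\medskip\noindent\emph{Step 2: decreasing depths.} Fix $h\in(0,\gamma]$, and let $t$ be the first time with $\sigma_t\geq hn$. We claim that along a subsequence there are times $i<t$ with
\begin{equation}\label{pass}
\lim s_i/n=\lim\sigma_i/n\in(0,h].
\end{equation}

Put $\rho=n^{-1/8}$, $\kappa=1/\log n$ and $M_j=(1+L\kappa)a_j$. Call $j$ a \emph{return} if $a_j<\rho$. By Lemma~\ref{local}(iv) there are $O(n/\log n)$ returns. Hence $\sum r_j/a_j=o(n)$, and $\log(r_j/r_0)=\sum_{l<j}\log M_l+o(n)$ uniformly in $j$. Define, backwards in time,
\[
b_t=\kappa\rho,\qquad b_j=\min\{\kappa\rho,\ \kappa a_j,\ b_{j+1}/M_j\},\qquad
\Delta_j=\log\frac{b_{j+1}}{M_jb_j}\geq0 .
\]
We call $\Delta_j$ the \emph{loss} at time $j$. By Lemma~\ref{local}(i),
\begin{equation}\label{incl}
f^{j-i}(B(y_i,b_i))\subset B\big(y_j,\,b_je^{-\Delta_i-\dots-\Delta_{j-1}}\big)\qquad(i<j\leq t).
\end{equation}
Since $\log(b_0/r_0)\leq\sigma_0=o(n)$, we also have
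\begin{equation}\label{gap}
\log(b_j/r_j)\leq\sum_{l<j}\Delta_l+o(n).
\end{equation}
Taking $j=t$ shows that the total loss is at least $hn-o(n)$. We sort the times with $\Delta_j>0$ into three classes.

If $j$ is not a return, then $b_j=\kappa\rho$ and $\Delta_j\leq\log(1/\rho)$. Divide the sphere into $O((\kappa\rho)^{-2})$ cells of diameter at most $\kappa\rho/2$. If $i<j$ are two such times and $y_i,y_j$ lie in the same cell, then $\Delta_i+\dots+\Delta_{j-1}<\log2$, by~\eqref{incl} and Lemma~\ref{local}(iii). So these times have total loss $O((\kappa\rho)^{-2}\log n)=o(n)$.

The returns with $\Delta_j\leq3\log(1/\kappa)$ have total loss $O(n\log\log n/\log n)=o(n)$.

Call the remaining returns \emph{essential}, and attach each to the nearest critical point. For such a return $b_j=\kappa a_j$, so $b_{j+1}\geq e^{2\Delta_j/3}a_j^2$. Put $R=e^{\Delta_j/4}a_j$. For large $n$ we have $(1+L)R^2\leq b_{j+1}$. Thus $R$ is small and $f(B(y_j,R))\subset B(y_{j+1},b_{j+1})$. If $j'>j$ is an essential return to the same critical point, then
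\[
f^{j'-j}(B(y_j,R))\subset B(y_{j'},b_{j'})\subset B(y_j,C(a_j+a_{j'})).
\]
Lemma~\ref{local}(iii) gives $R\leq C(a_j+a_{j'})$. Since $R/a_j\to\infty$, we obtain
\begin{equation}\label{decrease}
s_{j'}\leq s_j-\Delta_j/5 .
\end{equation}
For the last essential return to a given critical point, $R\leq1$ gives $\Delta_j\leq4s_j$. Summing, the essential returns to $c$ have total loss at most $5s_{i(c)}$, where $i(c)$ is the first of them.

Pass to a subsequence on which the same times $i(c)$ exist, their order is fixed, and each $s_{i(c)}/n$ converges. Some limit is positive, because the total loss is at least $hn-o(n)$. Let $i$ be the earliest $i(c)$ with a positive limit. The loss before $i$ is $o(n)$, so~\eqref{gap} gives $\sigma_i-s_i=o(n)$. As $\sigma_i<hn$, this proves~\eqref{pass}.

\medskip\noindent\emph{Step 3: conclusion.} Apply Step 2 a total of $\#\CC+1$ times. Begin with $h=\gamma$, and then let $h$ be half of the previous limit. Each new time precedes the previous one. Two of these times, $i<i'$, are attached to the same critical point, and their limits in~\eqref{pass} satisfy $0<\alpha<\alpha'$. By $(*)$ there is $h'>0$ such that $\sigma_j\geq h'n$ on $[i,i']$.

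Put $R_i=na_i$ and $R_{j+1}=R_j(|Df(y_j)|+LR_j)$. The numbers $u_j=\log(R_j/r_j)$ are non-negative, $u_i=o(n)$, and
\[
u_{j+1}\leq u_j+2C_0r_j/a_j+\log\min\{Le^{u_j},\,1+LR_j/a_j\}.
\]
As long as $u_j\leq h'n/2$, the increment is exponentially small whenever $a_j\geq e^{-h'n/4}$. The number of other times is bounded, by Lemma~\ref{local}(iv), and at those times $u_{j+1}\leq2u_j+C$. Hence $u_j=o(n)$ on $[i,i']$.

So $a_{i'}$ and $R_{i'}$ are both $e^{-\alpha'n+o(n)}$, which is smaller than $a_i$. Therefore
\[
f^{i'-i}(B(y_i,na_i))\subset B(y_{i'},R_{i'})\subset B(y_i,Ca_i),
\]
contrary to Lemma~\ref{local}(iii).
\end{proof}

We shall use the proposition in a form that allows small errors.

\begin{Cor}\label{tube}
For every $\gamma>0$ there is $\theta>0$ such that the following holds for all large $n$. Let $y_0\in\JJ$, $y_j=f^j(y_0)$ and $m\leq n$. Let $X_j\ni y_j$, $0\leq j\leq m$, be connected sets such that $f(X_j)$ lies in the $e^{-\gamma n}$-neighbourhood of $X_{j+1}$ for $j<m$. If $X_m\subset B(y_m,e^{-\gamma n})$, then $X_j\subset B(y_j,e^{-\theta n})$ for all $j$.
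\end{Cor}

\begin{proof}
Take $\theta$ from Proposition~\ref{promotion} for $\gamma/3$. Put $r_0=e^{-\theta n}$, and let $r_{j+1}$ be the minimum of $e^{-\theta n}$ and the value given by~\eqref{radii}. Applying the proposition from the last time at which the radius was $e^{-\theta n}$, we get $r_j\geq e^{-\gamma n/3}$ for all $j\leq m$. By Lemma~\ref{local}(ii) there is $r_j'\leq r_j$ such that
\[
\dist(f(w),y_{j+1})\geq r_{j+1}+C^{-1}r_j^2>r_{j+1}+e^{-\gamma n}\qquad(w\in\partial B(y_j,r_j')).
\]
If $X_{j+1}\subset B(y_{j+1},r_{j+1})$, then $X_j$ misses this circle, and so $X_j\subset B(y_j,r_j)$. Backward induction finishes the proof.
\end{proof}

\section{Transversality}\label{S:trans}

Use the coefficients as complex coordinates $\lambda$ near $f=f_{\lambda_0}$ in $\Rat_d$ or $\Poly_d$. In $\Rat_d$, one non-zero coefficient is normalised to $1$. Fix $c,c'\in\CC$, possibly equal, with continuations $c(\lambda)$ and $c'(\lambda)$. Put
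\[
\xi_j(\lambda)=f_\lambda^j(c(\lambda)),\qquad v_j=\xi_j(\lambda_0),\qquad g_m(\lambda)=\xi_m(\lambda)-c'(\lambda),
\]
where the difference is taken in a standard chart at $c'$.

\begin{Def}
Let $\vep>0$. An \emph{$(\vep,n)$-isolated return} is a pair $(m,\delta)$, with $1\leq m\leq n$ and $e^{-n}\leq\delta\leq e^{-5\vep n}$, such that
\[
\dist(v_m,c')\leq\delta,\qquad\dist(v_j,c')\geq\delta e^{4\vep n}\quad(1\leq j<m).
\]
\end{Def}

\begin{Prop}\label{trans}
Let $\vep>0$. If $n$ is large, then every $(\vep,n)$-isolated return satisfies $|dg_m(\lambda_0)|\geq\delta e^{3\vep n}$.
\end{Prop}

The use of $f_*$ for such statements goes back to W.~Thurston~\cite{DH}. It was developed by A.~Epstein~\cite{Ep} and by G.~Levin, W.~Shen and S.~van Strien~\cite{LSS} for exact relations, and by G.~Levin~\cite{Le} for summable orbits. Those arguments exclude an invariant differential. Here we must exclude an almost invariant one with a growing number of poles.

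For the rest of this section we assume that the proposition fails along a sequence $n\to\infty$, and we again pass to subsequences freely.

\subsection{An almost invariant differential}

\begin{Lem}\label{Q}
There is a differential $Q=Q_n$, with $\|Q\|=1$ and poles in $\cA\cup\{v_1,\dots,v_m\}$, such that the following hold for $\mu=|Q|$ and $\eta=Ce^{-\vep n}$.
\begin{enumerate}[(i)]
\item The residues of $Q$ have norm at most $e^{Cn}$, and $\mu(B(y,s))\leq e^{Cn}s$ for all $y$ and $s$.
\item $\mu(B(v_m,\delta))\leq\eta$.
\item $\|Q-f_*Q\|\leq\eta$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $z$ be the chart at $c'$. Put $\alpha_m=dz$ at $v_m$ and $\alpha_j=(f^{m-j})^*\alpha_m$ at $v_j$. Define
\[
q=\sum_{j=1}^mq_{v_j,\alpha_j},\qquad \tilde q=q-q_{v_m,dz}+q_{c',dz},\qquad Q=q/\|q\|.
\]
Let $r=\delta e^{4\vep n}$. The only pole of $q$ in $B(v_m,r/2)$ is $v_m$, with residue $1$. Cauchy's formula on concentric circles gives $\|q\|\geq r/C$. Since $|\alpha_j|\leq CL^n$, part (i) follows. On the same disc $Q=(a/(z-v_m)+h(z))\,dz^2$, where $|a|\leq C/r$ and $h$ is holomorphic with $L^1$-norm at most $C$. Hence $\mu(B(v_m,\delta))\leq C\delta/r$, which gives (ii).

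In $q-f_*\tilde q$ the residues at $v_2,\dots,v_m$ cancel, so its poles lie in $\cA$ and at the critical values. We compute the residues at the latter.

Let $X$ be a meromorphic vector field that vanishes on $\cA$ and has at most simple poles, all at critical points. Then $\dot f=Df\cdot X$ is a tangent vector to the parameter space. We denote derivatives in this direction by a dot. The polar parts of $X$ are arbitrary, so the velocities of the critical values outside $\cA$ can be prescribed freely.

Choose a smooth vector field $V$ that vanishes on $\cA$, equals the velocity at each critical value and at $v_1,\dots,v_m$, and is holomorphic near all these points. The poles cancel in
\[
W=f^*V-X=\frac{V\circ f-\dot f}{f'},
\]
so $W$ is smooth and $\bar\partial W=f^*\bar\partial V$. Moreover, $W=0$ on $\cA$, $W(v_j)=\dot v_j$ for $1\leq j<m$, and $W(c')=-\dot f'(c')/f''(c')=\dot c'$. By~\eqref{stokes},
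\[
\langle q-f_*\tilde q,V\rangle=\langle q,V\rangle-\langle\tilde q,W\rangle=\dot v_m-\dot c'=\dot g_m .
\]
So the residues of $q-f_*\tilde q$ outside $\cA$ are $O(|dg_m(\lambda_0)|)$, and they determine this differential. Therefore $\|q-f_*\tilde q\|\leq C\delta e^{3\vep n}$. By~\eqref{dipole} we also have $\|q-\tilde q\|\leq Cn\delta$. Dividing by $\|q\|\geq r/C$ gives (iii).
\end{proof}

Let $\nu_n=\overline Q/|Q|$ be the line field of $Q$. Part (iii) implies that, for every $k\geq0$ and every disc $E$,
\begin{equation}\label{inv}
\mu(f^k(E))\geq\mu(E)-2k\eta,\qquad\int|(f^k)^*\nu_n-\nu_n|^2\,d\mu\leq2k\eta .
\end{equation}
For the first inequality, note that $f_*\mu\geq|f_*Q|$ and that the two masses differ by at most $\eta$. Hence $\|f_*\mu-\mu\|\leq2\eta$. For the second, the integral equals $2\operatorname{Re}\int(Q-f^k_*Q)\,\nu_n$.

\subsection{Concentration of mass}

Fix a small constant $S>0$, the \emph{large scale}, and put $K=n^3$. Let $\rho_k(y)$ be the radius of the largest disc about $y$ contained in
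\[
\Omega_k(y)=\{w:\dist(f^j(w),f^j(y))<S\text{ for }0\leq j\leq k\}.
\]
If a circle about $y$ lies in $\Omega_k(y)$, then so does the disc it bounds, by the maximum principle applied to one iterate at a time. Hence every circle about $y$ of radius larger than $\rho_k(y)$ contains a point outside $\Omega_k(y)$.

Now $f^j$ maps $B(y,\rho_k(y))$ into $\Omega_{k-j}(f^j(y))$. In a standard chart at $f^j(y)$, it therefore omits $\infty$ and two values at distances $2\rho_{k-j}(f^j(y))$ and $4\rho_{k-j}(f^j(y))$ from the origin. Schottky's theorem and the Schwarz lemma give
\begin{equation}\label{schottky}
f^j\big(B(y,t\rho_k(y))\big)\subset B\big(f^j(y),Ct\rho_{k-j}(f^j(y))\big)\qquad(j\leq k,\ t\leq1/2).
\end{equation}

\begin{Lem}\label{conc}
For large $n$, if $\mu(B(y,s))\geq2\tau$ and $\tau\geq e^{-5\sqrt n}$, then $\rho_K(y)\leq Cs/\sqrt\tau$.
\end{Lem}

\begin{proof}
Let $\kappa_0>0$ be a small constant. Call a triple $(y,s,k)$, with $k\leq K$, \emph{concentrated} if
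\[
\mu(B(y,s))\geq2\tau-2(K-k)\eta\quad\text{and}\quad\kappa:=s/\rho_k(y)\leq\kappa_0\sqrt\tau .
\]
Since $K\eta=o(\tau)$, such a disc has mass at least $\tau$. So $s\geq e^{-Cn}$ by Lemma~\ref{Q}(i). We show that a concentrated triple with $k\geq n^2$ gives another one, in which $\kappa$ is at least halved and $k$ has dropped by at most $n$. If we could start with $k=K$, then after $O(n)$ rounds we would contradict $s\geq e^{-Cn}$. Thus this will prove the lemma.

If $B(y,D)$ contains no pole and $D\geq s$, then $\mu(B(y,s))\leq(s/D)^2$ by subharmonicity. So there is a pole $x$ with
\[
\dist(x,y)\leq s/\sqrt\tau\leq\kappa_0\rho_k(y).
\]
Suppose that $x\in\cA\cap\JJ$. Cauchy's estimate gives $|Df^k(x)|\leq C/\rho_k(y)\leq e^{Cn}$. This is impossible, since $x$ lands on a repelling fixed point and $k\geq n^2$. Suppose that $f$ is a polynomial and $x=\infty$. Then $f^n(B(y,s))\subset B(\infty,e^{-n^2})$, which contradicts~\eqref{inv} and Lemma~\ref{Q}(i).

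Hence $f^j(x)=v_m$ for some $j<n$. Put $y'=f^j(y)$ and $\rho'=\rho_{k-j}(y')$. By~\eqref{schottky},
\[
f^j(B(y,s))\subset B(y',C\kappa\rho'),\qquad\dist(y',v_m)\leq C\kappa_0\rho' .
\]
So $B(v_m,2C\kappa_0\rho')$ has mass at least $\tau$, and its radius exceeds $\delta$ by Lemma~\ref{Q}(ii). It follows that $\dist(y',c')\leq3C\kappa_0\rho'$.

Since $c'$ is a simple critical point, $f$ maps $B(y',C\kappa\rho')$ into $B(f(y'),s')$, where $s'=C'\kappa\kappa_0\rho'^2$. Also $f(B(y',\rho'))$ contains $B(f(y'),\rho'^2/C')$, so $\rho_{k-j-1}(f(y'))\geq\rho'^2/C'$. Here $C'$ does not depend on $\kappa_0$. If $C'^2\kappa_0\leq1/2$, then $(f(y'),s',k-j-1)$ is the required triple.
\end{proof}

\subsection{Reaching the large scale}

Let $Z$ be the set of zeros and poles of $Q$. There are $N\leq n+3$ poles and $N-4$ zeros, so $Z$ has at most $3n$ points, counted with multiplicity. Choose a standard chart $z$, depending on $n$, in which $Z\subset\{|z|\leq n\}$. Put $T=n^{1/10}$.

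\begin{Lem}\label{heavy}
There are a pole $x$ and a number $R\in(0,1]$ such that the following hold in the coordinate $\zeta=(z-x)/R$.
\begin{enumerate}[(i)]
\item The density of $\mu$ is at least $e^{-o(n)}$ at all points with $|\zeta|\leq3$ whose Euclidean distance to $Z$ is at least $e^{-T/2}$.
\item For some $k\leq K$, the map $F_k(\zeta)=f^k(x+R\zeta)$ has spherical derivative $F_k^\#>n^4$ somewhere in the unit disc.
\end{enumerate}
\end{Lem}

\begin{proof}
Distances in this proof are Euclidean. Write $Q=\phi(z)\,dz^2$, where $\phi=\sum_pa_p/(z-p)$, the sum is over the poles, and $\sum_p a_p=0$. Subharmonicity at infinity gives $\int_{|z|<2n}|\phi|\geq3/4$.

A \emph{$t$-cluster} is the set of poles in one component of the $t$-neighbourhood of the set of poles. For each cluster $\KK$, choose $p_\KK\in\KK$ and put $a(\KK)=\sum_{p\in\KK}a_p$. Let $\phi_t=\sum a(\KK)/(z-p_\KK)$, the sum being over the $t$-clusters.

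Let $t$ run through the $O(n^2)$ powers of $2$ between $e^{-n^2}$ and $4n$, and take $L^1$-norms on $\{|z|<2n\}$. For the largest $t$ we have $\phi_t=0$. For the smallest, $\phi-\phi_t$ has norm $o(1)$, by~\eqref{dipole} and Lemma~\ref{Q}(i). A $t$-cluster has diameter at most $2Nt$, so by~\eqref{dipole} the norm of $\phi_t-\phi_{2t}$ is at most $Cn^4t\max|a(\KK)|$, the maximum being over $t$-clusters. Hence there are $s\leq4n$ and an $s$-cluster $\KK$ with $s|a(\KK)|\geq n^{-7}$.

Now decrease $t$ from $s$ to $0$. Whenever the cluster splits, follow a piece for which $|a(\cdot)|/\#(\cdot)$ has not decreased. We arrive at a pole $x$ whose $t$-cluster $\KK_t$ satisfies $|a(\KK_t)|\geq|a(\KK)|/N$ for all $t\leq s$. The boundary of the corresponding component has length at most $2\pi Nt$. By the residue theorem it contains a point $y_t$, at distance $t$ from the set of poles, with
\begin{equation}\label{ray}
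t\leq|y_t-x|\leq2Nt,\qquad|\phi(y_t)|\geq\frac{n^{-10}}{st}.
\end{equation}

By the pigeonhole principle there is $R\in[se^{-\sqrt n},se^{-\sqrt n/2}]$ such that the annulus $e^{-2T}<|\zeta|<e^{2T}$ contains $O(n^{3/5})$ points of $Z$. Factor $\phi$ into linear terms. On $e^{-T}\leq|\zeta|\leq e^T$, the factors coming from points outside the annulus have product comparable in modulus to a monomial. So there are real numbers $A,B$ such that the function
\[
\log|R^2\phi(x+R\zeta)|-(A\log|\zeta|+B)
\]
is at most $Cn^{7/10}$ at distance at least $e^{-T}$ from the poles, and at least $-Cn^{7/10}$ at distance at least $e^{-T}$ from the zeros. Apply the upper bound at the points~\eqref{ray} with $t=e^{-T}R$ and $t=3R$. Since $A\log|\zeta|+B$ is monotone in $|\zeta|$, it is at least $-Cn^{7/10}$ for $e^{-T/2}\leq|\zeta|\leq3$. As $x\in Z$, the lower bound now gives (i).

By~\eqref{ray} and subharmonicity, the disc $|z-x|<3nt$ has mass at least $n^{-10}t/s$. Apply Lemma~\ref{conc} to it with $t=se^{-4\sqrt n}$. On discs this small the two metrics are proportional up to a factor $2$. We find that some $f^k$, $k\leq K$, maps the disc $|z-x|<Cn^6se^{-2\sqrt n}$ onto a set of spherical diameter at least $S$. In the coordinate $\zeta$ this disc has radius at most $Cn^6e^{-\sqrt n}$, and (ii) follows.
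\end{proof}

The next proof uses the rescaling argument of L.~Zalcman~\cite{Za} and R.~Brody~\cite{Br}, with a polynomial bound on the rescaling factor.

\begin{Lem}\label{large}
There are a disc $U$ meeting $\JJ$ and a continuous line field $\nu_*$ on $U$ such that, along a subsequence, $(f^l)^*\nu_n\to\nu_*$ almost everywhere on $U$ for every $l\geq0$.
\end{Lem}

\begin{proof}
Let $t_k$ be the largest $t\in[0,2]$ such that $F_j^\#\leq n^4$ on $\{|\zeta|<t\}$ for all $j\leq k$. Then $t_0=2$, and $t_K\leq1$ by Lemma~\ref{heavy}(ii). So $t_k-t_{k+1}\geq n^{-3}$ for some $k<K$. We have $F_{k+1}^\#\leq Ln^4$ on $\{|\zeta|<t_k\}$, and $F_{k+1}^\#(\zeta_n)>n^4$ at some point with $|\zeta_n|\leq t_k-n^{-3}/2$. The maps
\[
H_n(w)=F_{k+1}(\zeta_n+n^{-4}w),\qquad|w|<n/2,
\]
therefore converge along a subsequence to a non-constant meromorphic function $H$ on $\C$.

Since $\JJ$ is uncountable, $H$ is locally univalent at some $w_0$ with $H(w_0)\in\JJ$. The $H_n$ then have convergent inverse branches on a fixed neighbourhood of $H(w_0)$. This neighbourhood contains a repelling periodic point, whose backward orbit contains no critical point. A homoclinic orbit gives a small disc $U$ about it, and two univalent inverse branches $h_1,h_2$ of iterates of $f$ which map $\overline U$ to disjoint subsets of $U$.

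Take $i$ with $3n<2^i\leq6n$. The compositions of $i$ of the maps $h_1,h_2$ have pairwise disjoint images. Transport these images to the $\zeta$-plane by the inverse branch of $H_n$. One of them, $W'$, misses $Z$. Precompose the corresponding map with $O(\log n)$ further copies of $h_1$. By Koebe's theorem we obtain a univalent map $\psi_n:U\to W\subset W'$ such that, in the coordinate $\zeta$,
\[
|\psi_n'|\geq n^{-C},\qquad\dist(W,Z)\geq n^{-C},\qquad\diam W\leq n^{-2}\dist(W,Z).
\]
The map $\psi_n$ is an inverse branch of $f^{k_n}$ for some $k_n\leq2K$.

The logarithmic derivative of the coefficient of $Q$ is at most $3n/\dist(\cdot,Z)$. So the oscillation of $\nu_n$ on $W$ tends to zero. By Koebe's theorem, $\psi_n^*\nu_n$ converges along a subsequence, locally uniformly, to a continuous line field $\nu_*$. Finally, Lemma~\ref{heavy}(i) applies on $W$, so~\eqref{inv} gives
\[
\int_U|(f^l)^*\nu_n-\psi_n^*\nu_n|^2\leq e^{o(n)}(k_n+l)\,\eta\longrightarrow0 .
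\]
A diagonal subsequence converges almost everywhere for every $l$.
\end{proof}

The last step is a form of the classical argument on regular invariant line fields; compare~\cite[Chapter 3]{Mc}.

\begin{proof}[Proof of Proposition~\ref{trans}]
By Lemma~\ref{large}, the $\nu_n$ converge almost everywhere on $\bigcup_lf^l(U)$ to a line field $\nu$ with $(f^l)^*\nu=\nu_*$ on $U$ for all $l$. In particular $f^*\nu=\nu$. Call a point of $\JJ$ \emph{singular} if $\nu$ has no continuous representative near it. For some $l$ we have $f^l(U)\supset\JJ$. Every singular point is then a critical value of $f^l$, so there are finitely many of them.

A non-critical point is singular if and only if its image is. Since $f$ is generic, the strict forward and backward orbits of $c$ are infinite and contain no critical point. So neither $c$ nor $f(c)$ is singular. But in coordinates where $f(z)=z^2$ we have $\nu(z)=\nu(z^2)\bar z/z$ and $|\nu|=1$. Thus $\nu$ cannot be continuous at both points, and we have a contradiction.
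\end{proof}

\section{Parameter exclusion}\label{S:excl}

No bound on distortion is available, since the orbit may have had deep returns before time $m$. We show instead that $g_m$ is close to a polynomial of bounded degree on a suitable ball. Write $\B(\rho)=\{\lambda:|\lambda-\lambda_0|<\rho\}$.

\begin{Prop}\label{excl}
For every $\vep>0$ there is $\beta>0$ such that the following holds for large $n$. If $(m,\delta)$ is an $(\vep,n)$-isolated return, then for some $\rho\leq e^{-\vep n}$,
\[
\vol\{\lambda\in\B(\rho):\dist(\xi_m(\lambda),c'(\lambda))\leq\delta\}\leq e^{-\beta n}\vol\B(\rho).
\]
If $\lambda_0$ is real, the same estimate holds for the real points of $\B(\rho)$.
\end{Prop}

\begin{proof}
Let $\rho\leq e^{-\vep n}$ be maximal such that $\dist(\xi_m(\lambda),c'(\lambda))\leq\delta e^{\vep n}$ on $\B(\rho)$. On this ball $|g_m|\leq2\delta e^{\vep n}$. Cauchy's estimate and Proposition~\ref{trans} give $\rho\leq2e^{-2\vep n}$. By maximality,
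\begin{equation}\label{sup}
\sup_{\B(\rho)}|g_m|\geq\delta e^{\vep n}.
\end{equation}
Since $\dist(f_\lambda(w),f(w))\leq C|\lambda-\lambda_0|$, the sets $X_j=\xi_j(\B(\rho))$ satisfy the hypotheses of Corollary~\ref{tube} with $\gamma=\vep$. Hence
\begin{equation}\label{small}
\xi_j(\B(\rho))\subset B(v_j,e^{-\theta n})\qquad(0\leq j\leq m).
\end{equation}

We now pass to a much larger ball. Put $t=\log(8L)/(\theta n)$ and $u_j=(1-t)^j\vep n$. We claim that $\xi_j(\B(\rho e^{u_j}))\subset B(v_j,\pi/4)$ for $j\leq m$. This is clear for $j=0$. Assume it for some $j<m$, and apply the three circles theorem on each complex line through $\lambda_0$, in a standard chart at $v_j$. Together with~\eqref{small} it gives
\[
\dist(\xi_j,v_j)\leq(2e^{-\theta n})^t\leq\frac1{4L}\quad\text{on }\B(\rho e^{u_{j+1}}).
\]
On that ball, therefore, $\dist(\xi_{j+1},v_{j+1})\leq1/4+Ce^{-\vep n}<\pi/4$. The claim follows.

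As $m\leq n$, we have $u_m\geq bn$ for some $b>0$ independent of $n$. So $|g_m|\leq3$ on $\B(\rho e^{bn})$. Fix an integer $D\geq2/b$, and let $P$ be the Taylor polynomial of degree $D$ of $g_m$ at $\lambda_0$. Cauchy's estimates give $|g_m-P|\leq e^{-n}\leq\delta$ on $\B(\rho)$. Thus $|P|\leq3\delta$ on the set $Y$ that we wish to measure, while $\sup_{\B(\rho)}|P|\geq\delta e^{\vep n}/2$ by~\eqref{sup}.

The Remez inequality of Yu.~Brudnyi and M.~Ganzburg~\cite{BG} says that
\[
\sup_B|p|\leq\Big(\frac{4k\vol B}{\vol Y}\Big)^D\sup_Y|p|
\]
for a real polynomial $p$ of degree at most $D$, a ball $B\subset\mathbb R^k$ and a measurable set $Y\subset B$. Applied to the real and imaginary parts of $P$, it gives $\vol Y\leq Ce^{-\vep n/D}\vol\B(\rho)$. So we may take $\beta=\vep/(2D)$.

For polynomials of degree at most $D$, the supremum norms on the real and on the complex unit ball are equivalent. The same argument therefore proves the real case.
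\end{proof}

\section{Slowly recurrent maps}\label{S:end}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $f$ be generic and not slowly recurrent. No critical orbit hits a critical point, so there are $c\in\CC$ and $\alpha\in(0,1]$ such that $\dist(f^n(c),\CC)\leq e^{-\alpha n}$ for infinitely many $n$. Consider a large such $n$, and put $d_j=-\log\dist(f^j(c),\CC)$ for $1\leq j\leq n$.

By Lemma~\ref{local}(iv), at most $M$ of the $d_j$ are greater than or equal to $\alpha n/2$, where $M$ does not depend on $n$. Put $\vep=\alpha/(10M+10)$. Then there is an integer $s$ such that the interval $[s-4\vep n,s]$ lies in $[\alpha n/2,\alpha n]$ and contains no $d_j$. Let $m\leq n$ be the first index with $d_m>s$, and let $c'$ be the critical point nearest to $f^m(c)$. Then $(m,e^{-s})$ is an $(\vep,n)$-isolated return. Along a subsequence $c'$ is fixed, and Proposition~\ref{excl} applies.

Cover the generic maps by countably many bounded coordinate balls $\mathcal U$ on which the critical points are holomorphic functions of the parameter. Fix such a ball, two of these functions $c$ and $c'$, and a rational number $\beta>0$. For integers $m,s\geq1$ put
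\[
Y_{m,s}=\{\lambda\in\mathcal U\cap\mathcal X:\dist(f_\lambda^m(c(\lambda)),c'(\lambda))\leq e^{-s}\}.
\]
Let $E_{n,m,s}$ consist of the points of $Y_{m,s}$ that are centres of a ball in $\mathcal U\cap\mathcal X$ in which $Y_{m,s}$ has relative volume at most $e^{-\beta n}$. By the Besicovitch covering theorem, $E_{n,m,s}$ has outer measure at most $Ce^{-\beta n}$. So $E_n=\bigcup_{m,s\leq n}E_{n,m,s}$ has outer measure at most $Cn^2e^{-\beta n}$, and $\limsup E_n$ is a null set.

We have shown that every generic map that is not slowly recurrent lies in $\limsup E_n$ for one of the countably many choices of $(\mathcal U,c,c',\beta)$. This proves the theorem.
\end{proof}

The implication from TCE to CE for slowly recurrent maps was observed by M.~Bylund~\cite{By}. We include a proof, since it also gives part (i).

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $f$ be generic and slowly recurrent. Let $c\in\CC$, $y_j=f^{j+1}(c)$ and $\gamma>0$. Let $X_j$ be the component of $f^{-(n-j)}(B(y_n,e^{-\gamma n}))$ that contains $y_j$. By Corollary~\ref{tube}, $X_j\subset B(y_j,e^{-\theta n})$. By~\eqref{sr} with $\alpha=\theta/2$, no $X_j$ contains a critical point when $n$ is large. So $f^n$ is univalent on $X_0$, and the Schwarz lemma gives
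\[
|Df^n(f(c))|\geq\frac{e^{-\gamma n}}{C\diam X_0}.
\]
Since $\gamma$ is arbitrary, $\underline\chi(c)\geq0$. If $f$ is TCE, then $\diam X_0\leq e^{-\chi n}$, and so $\underline\chi(c)\geq\chi$. A TCE-map has no parabolic cycle, so (i) and (ii) are proved.

By~\cite{ABC2}, a slowly recurrent CE-map with simple critical points and $\JJ(f)\neq\hC$ is a Lebesgue density point of hyperbolic maps in $\Rat_d$. By the Lebesgue density theorem, the non-hyperbolic maps with this property form a null set. This gives (iii).
\end{proof}

\begin{Rem}
Propositions~\ref{promotion} and~\ref{trans} are proved by compactness, so we obtain no rate beyond~\eqref{sr}. For real quadratic maps the typical recurrence is polynomial~\cite{AM}. We do not know whether this holds in $\Rat_d$, nor whether the exponents in Corollary~\ref{cor}(i) are almost surely positive.
\end{Rem}

\end{document}
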